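\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\def\CC{\mathbb{C}}
\def\RR{\mathbb{R}}
\def\PP{\mathbb{P}}
\def\fa{\mathfrak{a}}
\def\fc{\mathfrak{c}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fk{\mathfrak{k}}
\def\fl{\mathfrak{l}}
\def\fm{\mathfrak{m}}
\def\fq{\mathfrak{q}}
\def\fr{\mathfrak{r}}
\def\fs{\mathfrak{s}}
\def\ft{\mathfrak{t}}
\def\fz{\mathfrak{z}}
\DeclareMathOperator{\lct}{lct}
\DeclareMathOperator{\exc}{exc}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\title{Pushforwards of Measures under Commutator Maps and Moment Maps}
\author{Claude}
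\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $G$ be a semisimple group over a local field of characteristic zero, and let $g\geq 2$.
We study the smoothness of pushforwards of smooth measures under the product of $g$ commutators.
For split simple $G$ we show that the critical order of smoothness is $(g-1)(2h^\vee-2)$, lowered by one in type $A$, and that every form of $G$ does at least as well.
The same number determines the minimal exponent of the representation variety of a surface group, and so tells for which $k$ this variety is $k$-rational.
For an arbitrary flat moment map, we show that the minimal exponent of the fibers controls the smoothness of pushforwards over every such field.
\end{abstract}

\tableofcontents

\section{Introduction}

\begin{definition}
\label{Regular}
Let $F$ be a local field of characteristic zero with module $|\cdot|$, so that $|z|=z\bar z$ when $F=\CC$, and let $\kappa>0$.
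A function $u$ on an $F$-manifold is of class $\Lambda^\kappa$ if, in local coordinates,
\begin{itemize}
\item $|u(y)-u(y')|\leq C|y-y'|^\kappa$, when $F$ is non-archimedean;
\item $u$ lies in the H\"older space $C^\kappa$, when $F=\RR$;
\item $u$ lies in the H\"older space $C^{2\kappa}$, when $F=\CC$.
\end{itemize}
A morphism $\varphi:X\to Y$ of smooth $F$-varieties is $\kappa$-regular if the pushforward of every smooth compactly supported measure on $X(F)$ has a density of class $\Lambda^\kappa$.
\end{definition}

If $\varphi$ is flat and its fibers have rational singularities, or (FRS) for short, then these densities are continuous.
This is due to Aizenbud and Avni \cite{AA} for $p$-adic fields and to Reiser \cite{Reiser} for $\RR$.
We ask how much better than continuous they are.
The expected answer involves the following invariant.

\begin{definition}
\label{Excess}
The minimal exponent $\tilde\alpha(W)$ of a function $W$ on a smooth variety is the negative of the largest root of $b_W(s)/(s+1)$, where $b_W$ is the Bernstein--Sato polynomial.
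Let $Z=\{f_1=\cdots=f_r=0\}$ have pure codimension $r$ in a smooth variety $X$.
Following \cite{CDMO}, $\tilde\alpha(Z)$ is the minimal exponent of $\sum\xi_if_i$ on $X\times(\CC^r\setminus 0)$.
We call $\exc(Z)=\tilde\alpha(Z)-r$ the excess of $Z$.
For a flat morphism $\varphi$ of smooth varieties, $\exc(\varphi)$ is the infimum of the excesses of its geometric fibers.
\end{definition}

The scheme $Z$ has rational singularities exactly when $\exc(Z)>0$, and $k$-rational singularities exactly when $\exc(Z)>k$ (see Theorem \ref{MinimalExponentFacts}).

The theory of (FRS) maps was created for one example, the commutator map
$$\Phi:G^{2g}\to G,\qquad \Phi(a_1,b_1,\ldots,a_g,b_g)=[a_1,b_1]\cdots[a_g,b_g].$$
Its fiber over $1$ is the representation variety $\Hom(\pi_1\Sigma_g,G)$ of a closed surface of genus $g$.

\begin{definition}
\label{Kappa}
For a simple complex Lie algebra with dual Coxeter number $h^\vee$, let $d=2h^\vee-2$.
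Let $\epsilon=1$ in type $A$ and $\epsilon=0$ otherwise, and put
$$\kappa_g=(g-1)d-\epsilon.$$
For a semisimple group or Lie algebra, $\kappa_g$ is the minimum of these numbers over its geometric simple factors.
\end{definition}

For example, $\kappa_g$ equals $(g-1)(2n-2)-1$ for $SL_n$, $2n(g-1)$ for $Sp_{2n}$ with $n\geq2$, and $58(g-1)$ for $E_8$.
Our principal result answers the question for $\Phi$.

\begin{theorem}
\label{MainTheorem}
Let $G\neq1$ be a connected semisimple group over $F$, and let $g\geq2$.
\begin{enumerate}
\item $\Phi$ is $\kappa$-regular for every $\kappa<\kappa_g$.
\item If $G$ is split, then $\Phi$ is not $\kappa$-regular for any $\kappa>\kappa_g$.
\item $\Phi$ is flat, and $\exc(\Phi)=\exc(\Hom(\pi_1\Sigma_g,G))=\kappa_g$.
Thus $\Hom(\pi_1\Sigma_g,G)$ is $k$-rational if and only if $k<\kappa_g$, and $k$-Du Bois if and only if $k\leq\kappa_g$.
\end{enumerate}
\end{theorem}

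Continuity of the density is what makes the representation zeta function of a compact $p$-adic group converge at $2g-2$.
Part (1) gives a rate of convergence.

\begin{corollary}
\label{ZetaTail}
Let $F$ be non-archimedean with valuation ring $\mathcal O$, maximal ideal $\mathfrak p$ and residue cardinality $q$.
Let $K\subset G(F)$ be a compact open subgroup, embedded in $GL_N(\mathcal O)$ by a faithful representation of $G$, and let $K_m$ be the kernel of reduction modulo $\mathfrak p^m$.
For $g\geq2$ and $\kappa<\kappa_g$,
$$\sum_{\pi\in\operatorname{Irr}K,\ \pi|_{K_m}\text{ nontrivial}}(\dim\pi)^{2-2g}=O(q^{-m\kappa}).$$
\end{corollary}

The comparison between regularity and excess holds for all moment maps:

\begin{theorem}
\label{MomentTheorem}
Let a connected reductive $F$-group act on a smooth affine symplectic $F$-variety, with a flat equivariant moment map $\mu$.
Then $\mu$ is $\kappa$-regular for every positive $\kappa<\exc(\mu)$.
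If $F=\CC$, it is not $\kappa$-regular for any $\kappa>\exc(\mu)$.
\end{theorem}

It was shown in \cite{AA} that $\Phi$ is (FRS) once $g$ exceeds an absolute constant.
Rational singularities of the representation variety for all $g\geq2$ were obtained by Budur \cite{Budur} in type $A$ and by Herbig, Schwarz and Seaton \cite{HSS} in general.
In our notation these results say that the excess is positive.
We do not use them, and since $\kappa_g\geq1$ we recover them.
That the minimal exponent should control $p$-adic oscillatory integrals is suggested in \cite{CMN,NV}, and at almost all primes it is predicted by the strong monodromy conjecture.
Theorem \ref{MomentTheorem} confirms this for moment maps, at every prime and uniformly in the fiber.
We do not prove it for arbitrary (FRS) maps.

The proof has three parts.
Section 2 treats homogeneous quadratic maps, for which Weyl differencing loses nothing.
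Section 3 reduces both theorems to such maps by means of the Marle--Guillemin--Sternberg normal form.
Section 4 computes the resulting threshold.
The main new step there is a lower bound in terms of Borel-stable subalgebras, followed by an estimate for their abelianizations that needs no case analysis.
Degeneration arguments were first applied to this problem in \cite{AA}, and integrals of the minors of $\ad\xi$ go back to \cite{JZ,AKOV}.

\subsection{Conventions}

\begin{itemize}
\item We fix a field embedding $F\hookrightarrow\CC$. Thresholds and minimal exponents are computed over $\CC$.
\item A test function is compactly supported, and is smooth or locally constant according to $F$.
\item $\psi$ is a nontrivial additive character of $F$, and $\hat u(\xi)=\int\psi(\xi\cdot y)u(y)dy$. For a vector, $|x|=\max|x_i|$.
\item $A\asymp B$ means that $A/B$ lies between two positive constants.
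\item Lie algebras are denoted by German letters, and $\langle\ ,\ \rangle$ is the Killing form of $\fg$.
\item $\lct_x$ is the log canonical threshold at $x$. Its properties are listed in Theorem \ref{LctFacts}.
\end{itemize}

\section{Pushforwards under Quadratic Maps}

Throughout this section $Q:F^n\to F^r$ is a homogeneous quadratic map, and $M_\xi$ is the Hessian matrix of $\xi\cdot Q$.
The first subsection bounds the Fourier transform of a pushforward by an exponent that does not depend on $F$.
The second identifies that exponent.

\subsection{Decay of the Fourier Transform}

For a matrix $M$, let $\Delta(M)$ be the largest module of a minor of $M$, including the empty minor $1$.
If $\sigma_j$ are the singular values or elementary divisors of $M$, then $\Delta(M)\asymp\prod\max(1,|\sigma_j|)$.
Hence, up to bounded factors, $\Delta$ is multiplicative in direct sums and unchanged by fixed changes of basis.
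Diagonalizing $M$ also shows that for fixed $R>0$ and large $N$,
\begin{equation}
\label{VolumeFormula}
\int_{|w|\leq R}(1+|Mw|)^{-N}dw\asymp\vol\{w:|w|\leq R,\ |Mw|\leq R\}\asymp\Delta(M)^{-1}.
\end{equation}

\begin{lemma}
\label{GaussBound}
For every test function $\phi$ on $F^k\times F^n$ and every $N$,
$$\left|\int\psi(\zeta\cdot p+\xi\cdot Q(v))\phi(p,v)\,dp\,dv\right|\leq C(1+|\zeta|)^{-N}\Delta(M_\xi)^{-1/2}.$$
The constant is uniform when $\phi$ varies smoothly over a compact set of parameters.
\end{lemma}

\begin{proof}
Integrating over $p$ first reduces us to $k=0$.
The square of the usual absolute value of the integral is
$$\int\psi(\xi\cdot Q(w))\int\psi(v\cdot M_\xi w)\,\phi(v+w)\overline{\phi(v)}\,dv\,dw.$$
Here $w$ stays in a bounded set, and the inner integral is $O((1+|M_\xi w|)^{-N})$.
Now apply \eqref{VolumeFormula}.
\end{proof}

Fix $\lambda_0\in F$ with $|\lambda_0|>1$.
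For $|\lambda|\geq1$ put
$$J_F(\lambda)=\int_{1\leq|\xi|\leq|\lambda_0|}\Delta(\lambda M_\xi)^{-1/2}d\xi.$$

\begin{lemma}
\label{Tau}
There is a number $\tau(Q)$, depending only on $Q$ over $\CC$, such that $J_F(\lambda)$ and $J_\CC(\lambda)$ are $O(|\lambda|^{-t})$ for all $t<\tau(Q)$, while $J_\CC(\lambda)\geq c|\lambda|^{-\tau(Q)}$ for some $c>0$.
\end{lemma}

\begin{proof}
By homogeneity, $J_F$ is comparable to an integral over $\PP^{r-1}(F)$.
Take a simultaneous log resolution, defined over $F$, of the nonzero ideals $I_k$ of $k\times k$ minors of $M_\xi$ on $\PP^{r-1}$.
In coordinates $y$ at a point of the resolution, $I_k=(y^{N_k})$ with $N_0=0$, and the Jacobian is a unit times $\prod y_i^{\nu_i-1}$ with $\nu_i\geq1$.
A dyadic region $|y_i|\asymp|\lambda|^{-w_i}$, $w_i\geq0$, contributes $\asymp|\lambda|^{-E(w)}$, where
$$E(w)=\nu\cdot w+\tfrac12\max_k\,(k-N_k\cdot w).$$
As $E(w)\geq\nu\cdot w$, the sum over all regions is $|\lambda|^{-\min E}$ times a factor bounded below by a constant and above by a power of $\log(2|\lambda|)$.
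Let $\tau(Q)$ be the least value of $\min E$ over the complex points of the resolution.
Every function $E$ that occurs at an $F$-point occurs at a complex point, so compactness finishes the proof.
\end{proof}

When $r=0$ we set $\tau(Q)=\infty$.

\begin{definition}
\label{QuadraticModel}
An analytic map $\varphi:X\to Y$ of $F$-manifolds has quadratic model $Q$ at $x$ if, in some analytic coordinates $(t,p,v)$ centered at $x$,
$$\varphi(t,p,v)=\beta_t(p,Q(v)),$$
where $\beta_t:(F^k\times F^r,0)\to(Y,\varphi(x))$ is an analytic family of isomorphisms of germs.
\end{definition}

\begin{theorem}
\label{ModelRegularity}
Suppose $\varphi$ has quadratic model $Q$ at $x$, and $0<\kappa<\tau(Q)-r$.
Then the pushforward of a smooth measure supported near $x$ has a density of class $\Lambda^\kappa$.
\end{theorem}

\begin{proof}
Fix $t$, and let $u_t$ be the pushforward of the corresponding slice of the measure under $(p,Q(v))$.
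By Lemmas \ref{GaussBound} and \ref{Tau},
$$\int|\hat u_t(\zeta,\xi)|(1+|\zeta|+|\xi|)^\kappa\,d\zeta\,d\xi\leq C+C\sum_{j\geq0}|\lambda_0|^{j(r+\kappa)}J_F(\lambda_0^j)<\infty.$$
By Fourier inversion, $u_t$ has a density of class $\Lambda^\kappa$, with bounds uniform in $t$.
These bounds survive applying $\beta_t$ and integrating over $t$.
\end{proof}

\subsection{Comparison with the Minimal Exponent}

\begin{lemma}
\label{ShellBound}
Let $u$ be compactly supported and of class $\Lambda^\kappa$ on $F^r$, and let $\chi$ be a test function on $F^r\setminus0$.
Then $\int\chi(\xi)\hat u(\lambda\xi)d\xi=O(|\lambda|^{-r-\kappa})$.
\end{lemma}

\begin{proof}
The integral equals $\int u(y)\hat\chi(\lambda y)dy$.
Since $\chi$ vanishes near $0$, we may subtract from $u$ its Taylor polynomial at $0$, or the constant $u(0)$ in the non-archimedean case.
The remainder is $O(|y|^\kappa)$, and rescaling $y$ gives the bound.
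\end{proof}

\begin{theorem}
\label{ComplexComparison}
Let $F=\CC$.
\begin{enumerate}
\item A $\kappa$-regular morphism $\varphi$ is flat, and $\exc(\varphi)\geq\kappa$.
\item If $Q^{-1}(0)$ has codimension $r$, then $\exc(Q^{-1}(0))=\tau(Q)-r$.
\end{enumerate}
\end{theorem}

\begin{proof}
For a function $W$ and a test function $\phi$, put
$$I_\phi(\lambda)=\int\psi(\lambda W)\phi,\qquad \tilde Z_\phi(s)=\frac1{\Gamma(s+1)}\int|W|^s\phi.$$
The formula for the Fourier transform of $|\lambda|^{-s-1}$ on $\CC$ gives positive constants $C,a$ with
\begin{equation}
\label{Mellin}
\int_\CC|\lambda|^{-s-1}I_\phi(\lambda)\,d\lambda=Ca^s\,\Gamma(-s)\,\tilde Z_\phi(s)
\end{equation}
for small negative $s$.
So if $I_\phi=O(|\lambda|^{-t})$ for all $\phi$ in a set with dense span, then $\tilde Z$ has no pole with $\operatorname{Re}s>-t$.
In that case $\tilde\alpha(W)\geq t$ by Theorem \ref{MinimalExponentFacts}(3).

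For (1), choose \'etale coordinates centered at a point of the target, and write $\varphi=(f_1,\ldots,f_r)$.
The densities are bounded, so locally $\vol\{|\varphi|\leq\delta\}=O(\delta^r)$.
The fiber therefore has threshold at least $r$, hence codimension $r$, and $\varphi$ is flat.
Take $W=\sum\xi_if_i$ on $\{\xi\neq0\}$ and $\phi=\chi(\xi)\phi_0(x)$.
Lemma \ref{ShellBound} gives $I_\phi=O(|\lambda|^{-r-\kappa})$, as required.

For (2), take $W=\xi\cdot Q(v)$ on $\{\xi\neq0\}$.
Lemmas \ref{GaussBound} and \ref{Tau} give $\tilde\alpha(W)\geq\tau(Q)$.
Conversely, let $\phi=\chi(\xi)e^{-\sum v_j\bar v_j}$, where $\chi\geq0$ is positive on the shell defining $J_\CC$.
A unitary change of variables diagonalizes $\xi\cdot Q$, and $\int_{\RR^2}e^{-x^2-y^2+i\sigma(x^2-y^2)}=\pi(1+\sigma^2)^{-1/2}$.
Hence $I_\phi(\lambda)$ is positive and $\asymp J_\CC(\lambda)$.
By Lemma \ref{Tau}, the left side of \eqref{Mellin} tends to infinity as $s$ decreases to $-\tau(Q)$.
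The continuation of $|W|^s$ takes place in tempered distributions, and $\phi$ is a limit in the Schwartz space of test functions on $\{\xi\neq0\}$.
So some test function also has a pole at $-\tau(Q)$, and $\tilde\alpha(W)\leq\tau(Q)$.
\end{proof}

\section{Reduction to a Quadratic Model}

We now construct quadratic models at points with closed orbit, first for moment maps and then for $\Phi$.
No other points need to be considered:

\begin{lemma}
\label{ClosedOrbits}
Let $\varphi:X\to Y$ be a morphism of smooth $F$-varieties, equivariant for a connected reductive group $G$, with $X$ affine.
Suppose every $x\in X(F)$ with Zariski-closed orbit has a neighborhood such that smooth measures supported in it push forward to densities of class $\Lambda^\kappa$.
Then $\varphi$ is $\kappa$-regular.
\end{lemma}

\begin{proof}
The points with such a neighborhood form an open $G(F)$-stable set.
By Kempf's theorem \cite{Kempf}, each $x\in X(F)$ admits a cocharacter $\gamma$ defined over $F$ such that $\lim_{t\to0}\gamma(t)x$ exists and has closed orbit.
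So this set is all of $X(F)$, and we conclude with a partition of unity.
\end{proof}

\subsection{Moment Maps}

The next theorem is the normal form of Marle \cite{Marle} and Guillemin--Sternberg \cite{GS}.
We include the proof to make clear that it works over $F$.

\begin{theorem}
\label{NormalForm}
Let an algebraic $F$-group $L$ act on an affine variety $X$, and let $x\in X(F)$ be a smooth point whose stabilizer has reductive identity component $H$.
Suppose that near $x$ we are given an analytic symplectic form $\sigma$ and an $\fl$-equivariant analytic moment map $\mu$ to $\fl^*$.
Put $E=\fl x\subset T_xX$ and $V=E^\perp/(E\cap E^\perp)$.
Then the quadratic moment map $Q:V\to\fh^*$ is a quadratic model of $\mu$ at $x$.
\end{theorem}

\begin{proof}
Let $\nu=\mu(x)$, and choose an $H$-stable complement $\Sigma$ to $\fl\nu$ in $\fl^*$.
Restriction identifies $\Sigma$ with the dual of the stabilizer $\fl_\nu$.
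We may therefore split it $H$-equivariantly as $\Sigma'\oplus\fh^*$, where $\Sigma'$ annihilates $\fh$.

The submanifold $L\times(\nu+\Sigma)$ of $T^*L$ is symplectic at $(1,\nu)$.
Indeed, a vector $(a,\zeta)$ in the kernel of the form has $\zeta=\pm a\nu$ and is such that $\Sigma$ annihilates $a$.
The first condition gives $\zeta=0$ and $a\in\fl_\nu$, and the second then gives $a=0$.
Reduce the product of this submanifold with $V$ by $H$.
The result is a symplectic germ $X_0=L\times_H(\Sigma'\times V)$ at $x_0=[1,0,0]$, with moment map
$$\mu_0[l,\eta,v]=l\cdot(\nu+\eta+Q(v)).$$
Choose complements $A$ to $\fl_\nu$ in $\fl$ and $A'$ to $\fh$ in $\fl_\nu$, and write $l=\exp(a)\exp(t)$ with $a\in A$, $t\in A'$.
This shows that $\mu_0$ has quadratic model $Q$, with $p=(a,\eta)$.
It remains to identify $\mu$ with $\mu_0$.

At both $x$ and $x_0$, the tangent space to the orbit is $E=\fl/\fh$, with the form determined by $\nu$, and the symplectic normal space is $V$.
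Let $E_0$ be the radical of $E$ and $E_1$ an $H$-stable complement.
By complete reducibility, both tangent spaces are the orthogonal sum of $E_1$, $V$ and the hyperbolic space $E_0\oplus E_0^*$.
So there is an $H$-equivariant symplectic isomorphism $T_xX\to T_{x_0}X_0$ which is the identity on $E$.

Choose an $H$-stable complement $N$ to $E$, and $H$-equivariant \'etale maps from $X$ and $X_0$ to their tangent spaces.
The preimages of $N$ are slices, and they identify both germs $\fl$-equivariantly with the germ of $L\times_HN$.
On this germ we now have two invariant symplectic forms which agree along the zero section.
The homotopy operator for the scaling of $N$ gives an invariant primitive of their difference, vanishing there to second order.
Moser's vector field then vanishes to second order at the base point.
After rescaling the coordinates it is as small as we wish, so its time-one flow is analytic near that point, also when $F$ is $p$-adic.
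This flow is an $\fl$-equivariant symplectomorphism.
Under it, $\mu$ and $\mu_0$ have the same differential and the same value at the base point, so they agree.
\end{proof}

\subsection{Commutator Maps}

For the fiber over $1$, the following lemma recovers the quadratic local models of Goldman and Millson \cite{GM}.

\begin{lemma}
\label{CommutatorModel}
Let $x\in G^{2g}(F)$ have closed orbit under conjugation, let $H$ be the identity component of its stabilizer, and write $\fg=\fh\oplus\fm$ as an $H$-module.
Then $\Phi$ has a quadratic model at $x$ which is the moment map of a symplectic $H$-module $V$ containing two copies of
$$U=\fh^{\oplus g}\oplus\fm^{\oplus(g-1)}$$
as a direct summand.
At $x=1$ we have $V\cong\fg^{\oplus2g}$, and $\Phi=\exp\circ Q$ in suitable coordinates on the source.
\end{lemma}

\begin{proof}
The group $H$ is reductive by Matsushima's criterion.
Let $c=\Phi(x)$ have Jordan decomposition $c_sc_u$, and let $L$ be the connected centralizer of $c_s$.
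It contains $c$ and $H$.
Write $\fg=\fl\oplus\fq$ with $\Ad(c)-1$ invertible on $\fq$.
Conjugation by $\exp\fq$ identifies the germ of $G$ at $c$ with that of $\fq\times L$.
Hence $X=\Phi^{-1}(L)$ is smooth at $x$, and near $x$ the map $\Phi$ is the product of $\Phi|_X$ with the identity of $\fq$.

After conjugating $x$ by an element of $L(F)$, we may assume that $\nu=\log c_u$ is as close to $0$ as we wish.
Near $x$ we can then write $\Phi|_X=c_s\exp\mu$, with $\mu$ an analytic map to $\fl\cong\fl^*$.
Let $\omega$ and $\varpi$ be the forms of Theorem \ref{QuasiHamiltonian}, and put $\sigma=\omega|_X-\mu^*\varpi$.
As $c_s$ is central in $L$, that theorem shows that $\sigma$ is closed and has moment map $\mu$.

Suppose $w\in T_xX$ lies in the kernel of $\sigma$.
Then $d\mu(w)=0$, so $d\Phi(w)=0$ and $\omega(w,T_xX)=0$.
The moment condition for $\omega$ also gives $\omega(w,\fg x)=0$.
Since $T_xX$ and $\fg x$ span the tangent space of $G^{2g}$, we get $w\in\ker\omega\cap\ker d\Phi=0$.
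So Theorem \ref{NormalForm} applies.

The radical of $E=\fl/\fh$ is $\fl_\nu/\fh$.
In the representation ring of $H$, therefore,
$$[V]=2g[\fg]-[\fq]-[\fl/\fh]-[\fl_\nu/\fh]=2[U]+[\fg/\fl_\nu].$$
At $x=1$ we have $H=L=G$, and the variables $t,p$ are absent.
\end{proof}

\section{Computation of the Threshold}

In this section everything is over $\CC$.
For a module $U$ over a Lie algebra $\fh$, the coordinates of $\xi\cdot u$ generate an ideal on $\fh\times U$.
Put
$$\ell(\fh,U)=\min_{\xi\neq0}\ \lct_{(\xi,0)}(\xi\cdot u).$$
By scaling $u$ and semicontinuity, this is also the least threshold on $(\fh\setminus0)\times U$.

\begin{lemma}
\label{TauThreshold}
Let $Q$ be the moment map of a symplectic $\fh$-module $V$ having $U\oplus U$ as a direct summand.
Then $\tau(Q)\geq\ell(\fh,U)$, with equality if $V\cong U\oplus U$.
\end{lemma}

\begin{proof}
Up to a fixed invertible matrix, $M_\xi$ is the action of $\xi$ on $V$.
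So $\Delta(\lambda M_\xi)^{1/2}\geq c\,\Delta(\lambda\xi|_U)$, and the two sides are comparable if $V\cong U\oplus U$.
By \eqref{VolumeFormula}, the integral of $\Delta(\lambda\xi|_U)^{-1}$ over the shell is comparable to the volume of $\{(\xi,u):|u|\leq1,\ |\xi\cdot u|\leq|\lambda|^{-1}\}$ over the shell.
That volume has decay exponent $\ell(\fh,U)$.
\end{proof}

We will compute $\ell(\fg,\fg^{\oplus g})$.
Subsection one bounds it by a minimum over subalgebras, subsection two estimates each term of the minimum, and subsection three completes the computation and passes to reductive subalgebras.

\subsection{Reduction to Borel-Stable Subalgebras}

Let $\fa$ be any Lie algebra.
For $\xi\in\fa^*$, let $\Pi_\xi$ be the alternating form $\xi([\cdot,\cdot])$, viewed as a map $\fa\to\fa^*$.
Let $I(\fa)$ be the ideal on $\fa^*\times\fa^g$ generated by the coordinates of $\Pi_\xi x_1,\ldots,\Pi_\xi x_g$, and put $c(\fa)=\lct_0I(\fa)$.
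For semisimple $\fg$, the Killing form identifies $I(\fg)$ with the ideal that defines $\ell(\fg,\fg^{\oplus g})$.

\begin{lemma}
\label{Splitting}
Let $\fa_\xi$ be the radical of $\Pi_\xi$, which is a subalgebra of even codimension.
Then
$$\lct_{(\xi,0)}I(\fa)\geq g\codim\fa_\xi+c(\fa_\xi).$$
\end{lemma}

\begin{proof}
Choose a complement to $\fa_\xi$, and write $x_j=(x_j',x_j'')$ with $x_j''\in\fa_\xi$.
In the corresponding blocks,
$$\Pi_{\xi+\delta}=\begin{pmatrix}P(\delta)&R(\delta)\\-R(\delta)^T&S(\delta)\end{pmatrix},$$
where $P(0)$ is invertible and $R,S$ are linear in $\delta$.
Near $(\xi,0)$, the ideal is generated by the new coordinates $x_j'+P^{-1}Rx_j''$ and by $S'(\delta)x_j''$, where $S'=S+R^TP^{-1}R$.
The new coordinates contribute $g\codim\fa_\xi$ to the threshold.
The ideals generated by $t^{-1}S'(t\delta)x_j''$ are isomorphic to one another for $t\neq0$.
At $t=0$ they specialize to the ideal generated by $S(\delta)x_j''$, which is the pullback of $I(\fa_\xi)$ along $\fa^*\to\fa_\xi^*$.
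Semicontinuity gives the claim.
\end{proof}

\begin{theorem}
\label{SubalgebraBound}
Suppose a connected solvable group $B$ acts on $\fa$ by automorphisms.
Then
$$c(\fa)\geq\min_\fs\ \bigl(g\codim\fs+\dim[\fs,\fs]\bigr),$$
where $\fs$ runs over the $B$-stable subalgebras of even codimension.
\end{theorem}

\begin{proof}
We use induction on $\dim\fa$.
Let $m=\dim[\fa,\fa]$.
If $m=0$, take $\fs=\fa$.
Otherwise, the ideal involves only the restriction of $\xi$ to $[\fa,\fa]$, so we may let $\xi$ range over $[\fa,\fa]^*$.
Blow up $\{\xi=0\}$.
In a chart $\xi=z\xi'$, the ideal is $z$ times an ideal in the variables $(\xi',x)$, and the Jacobian is $z^{m-1}$.
Therefore
$$c(\fa)=\min\Bigl(m,\ \min_{\xi\neq0}\lct_{(\xi,0)}I(\fa)\Bigr).$$
The first entry is the term $\fs=\fa$.
The lines on which the second minimum is attained form a nonempty closed $B$-stable subset of $\PP([\fa,\fa]^*)$.
By Borel's fixed point theorem, it is attained at an eigenvector $\xi$ of $B$.
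Then $\fa_\xi$ is a proper $B$-stable subalgebra of even codimension.
Apply Lemma \ref{Splitting}, and then the inductive hypothesis to $\fa_\xi$.
\end{proof}

\subsection{Abelianizations}

Let $\fg$ be simple, with maximal torus and Borel subgroup $T\subset B$.
Let $e$ be a root vector for the highest root $\theta$, and let $h$ be the coroot of $\theta$.
The following facts are standard \cite{CM,Wang}.
The eigenvalues of $h$ define a grading $\fg=\bigoplus_{i=-2}^2\fg_i$ with $\fg_2=\CC e$.
The bracket $\fg_1\times\fg_1\to\fg_2$ is a symplectic form.
The centralizer of $e$ is
$$\fc=\fg^\natural\oplus\fg_1\oplus\fg_2,$$
where $\fg^\natural$ is the orthogonal complement of $h$ in $\fg_0$, and $\fc$ has codimension $d$.
The algebra $\fg^\natural$ is reductive, and its center has dimension at most $\epsilon$.

\begin{theorem}
\label{AbelianizationBound}
Let $\fs\subset\fc$ be a $B$-stable subalgebra of even codimension $k$ in $\fc$.
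Then $\dim\fs/[\fs,\fs]\leq k+\epsilon$.
\end{theorem}

\begin{proof}
For $\mathfrak{sl}_2$ this is clear, since $\dim\fc=1$.
Assume the rank is at least two, so that $\fg_1\neq0$ and $\fg_{\pm1}$ generate $\fg$.
Both $\fs$ and $[\fs,\fs]$ are $T$-stable, hence graded.
Put $a_i=\dim\fs_i/[\fs,\fs]_i$ and $\ft_\fs=\ft\cap\fs$.
Stability under $B$ gives
\begin{equation}
\label{Star}
\text{every positive root that is nonzero on $\ft_\fs$ is a root of $\fs$.}
\end{equation}

Say that a pair $\pm\alpha$ of roots of $\fg^\natural$ has type $j$ if exactly $j$ of its members are roots of $\fs$.
Pairs of type $0$ vanish on $\ft_\fs$ by \eqref{Star}.
Let $n$ be the number of pairs of type $1$.
Let $\fr$ be the sum of $\ft_\fs$ and of both root spaces of every pair of type $1$ or $2$, so that $\dim\fr=\dim\fs_0+n$.
Let $b_0$ be the codimension of $\fr$ in $\fg^\natural$, and $b_1$ the codimension of $\fs_1$ in $\fg_1$.
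Then
$$k\geq n+b_0+b_1.$$

\emph{Step 1: $a_0\leq n+\epsilon$.}
The root vectors and coroots of pairs of type $2$ lie in $[\fs,\fs]$.
The common kernel $\fz\subset\ft_\fs$ of these roots is a complement to the span of these coroots.
Suppose that $n'$ pairs of type $1$ are nonzero on $\fz$.
Their root vectors in $\fs$ also lie in $[\fs,\fs]$, so $a_0\leq n-n'+\dim\fz$.
An element of $\fz$ on which these $n'$ pairs vanish is central in $\fg^\natural$.
Hence $\dim\fz\leq n'+\epsilon$.

\emph{Step 2: $a_1\leq b_0+1$.}
Let $\Gamma$ be the set of roots of $\fs_1$ which are not roots of $[\fs,\fs]$.
Let $A\subset\fg_{-1}$ be the sum of the root spaces for $-\Gamma$, so that $\dim A=a_1$.
There are finitely many nilpotent orbits, so one of them meets $A$ in a dense subset.
For general $\eta\in A$ we thus have $A\subset[\fg,\eta]$, and by degrees $A\subset[\fg_0,\eta]$.
Let $\operatorname{pr}:\fg_{-1}\to A$ be the $T$-equivariant projection.
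It follows that
$$\rho:\fg_0\to A,\qquad\rho(x)=\operatorname{pr}[x,\eta]$$
is surjective.
The roots in $\Gamma$ vanish on $\ft_\fs$.
Moreover, if $\gamma,\gamma'\in\Gamma$, then $\gamma-\gamma'$ is not a root of $\fs$, since otherwise $\gamma$ would be a root of $[\fs,\fs]$.
By symmetry neither is $\gamma'-\gamma$.
Hence $\fr\subset\ker\rho$, and $\fr$ has codimension $b_0+1$ in $\fg_0$.

\emph{Step 3: the case $\fs_1\neq\fg_1$.}
If $[\fs_1,\fs_1]\neq0$, then $a_2=0$ and $a_1\leq b_0+1\leq b_0+b_1$, so we are done by Step 1.
If $[\fs_1,\fs_1]=0$, then $\fs_1$ is isotropic, and $a_1\leq\dim\fs_1\leq b_1$.
A root of $\fg_1$ missing from $\fs$ vanishes on $\ft_\fs$ by \eqref{Star}, but does not vanish on $\ft\cap\fg^\natural=\ker\theta$.
So $b_0\geq1\geq a_2$, and again we are done.

\emph{Step 4: the case $\fs_1=\fg_1$.}
Now $a_2=0$, and it suffices to exclude $a_1=b_0+1$.
Suppose this equality holds, so that $\eta\neq0$ and $\ker\rho=\fr$.
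Let $\fk$ be the centralizer of $\eta$ in $\fg_0$.
Since $\eta$ is orthogonal to $[\fs_0,\fg_1]$, it commutes with $\fs_0$.
Thus
$$\fs_0\subset\fk\subset\fr\subset\fg^\natural.$$

Complete $\eta$ to an $\mathfrak{sl}_2$-triple $(\eta,h',\eta')$ with $h'\in\fg_0$ and $[h',\eta]=2\eta$.
The element $z=h'+2h$ lies in $\fk$.
It is orthogonal to $h$ because $\fk\subset\fg^\natural$, and to $h'=[\eta,\eta']$ because it commutes with $\eta$.
So $\langle z,z\rangle=0$.
As $\ad z$ is semisimple with integer eigenvalues, $z=0$.
Consequently $\fk$ is the centralizer of the triple, the Killing form is nondegenerate on $\fk$, and $[\fg_0,\eta]=\fg_{-1}$.

The $n$ root vectors of $\fs_0$ from pairs of type $1$ are orthogonal to $\fs_0$.
Nondegeneracy therefore gives $\dim\fk\geq\dim\fs_0+n$, that is, $\fk=\fr$.
In particular $\fr$ is a subalgebra, so the coroots of its roots lie in $\ft_\fs$.
Hence the roots of $\fr$ are orthogonal to all roots of type $0$.
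A sum of one root of each kind is orthogonal to neither summand, so it is not a root.
This shows that $\fk$ is an ideal of $\fg_0$.

An ideal that kills $\eta$ kills $[\fg_0,\eta]=\fg_{-1}$, and then also the dual space $\fg_1$.
So $\fk$ is central in $\fg$, and $\fk=0$.
It follows that $\fs_0=0$ and $\dim\fg_0=\dim\fg_1$.
But then $k=\dim\fg^\natural=\dim\fg_1-1$ is odd, a contradiction.
\end{proof}

The parity hypothesis cannot be dropped: the inequality fails for $\fs=\fg_1\oplus\fg_2$ in type $G_2$.

\subsection{Semisimple Algebras and Their Reductive Subalgebras}

\begin{theorem}
\label{Threshold}
Let $\fg\neq0$ be semisimple and $g\geq2$.
Then $\ell(\fg,\fg^{\oplus g})=\dim\fg+\kappa_g$.
\end{theorem}

\begin{proof}
First let $\fg$ be simple.
By Borel's fixed point theorem, the minimum defining $\ell$ is attained at $e$.
Let $\fs\subset\fc$ be as in Theorem \ref{AbelianizationBound}.
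Then
$$gk+\dim[\fs,\fs]\geq gk+\dim\fc-2k-\epsilon\geq\dim\fc-\epsilon.$$
Lemma \ref{Splitting} and Theorem \ref{SubalgebraBound} now give
$$\ell(\fg,\fg^{\oplus g})\geq gd+c(\fc)\geq gd+\dim\fc-\epsilon=\dim\fg+\kappa_g.$$
The blowup formula in the proof of Theorem \ref{SubalgebraBound} then shows that $c(\fg)=\dim\fg$.

In general, the threshold at $(\xi,0)$ is a sum over the simple factors.
Each factor contributes at least its dimension, and a factor in which $\xi$ is nonzero contributes at least $\kappa_g$ more.
This proves the lower bound.

For the upper bound, take a simple factor attaining $\kappa_g$.
Outside type $A$, let $S$ be the orbit of its highest root vector.
For $\mathfrak{sl}_n$, let $S$ be the union of the orbits of the nonzero multiples of $\operatorname{diag}(1,\ldots,1,1-n)$.
Then $\dim S=d+\epsilon$, and $\ad\xi$ has rank $d$ for $\xi\in S$.
The tuples with $\xi\in S$ and all $[\xi,x_j]=0$ form a set of codimension $\dim\fg-d-\epsilon+gd=\dim\fg+\kappa_g$, and a threshold is at most a codimension.
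\end{proof}

The other quadratic models are no worse than the one at $1$.
The proof applies Richardson's tangent space argument \cite{Richardson} to jets.

\begin{lemma}
\label{Subgroups}
Let $H\subset G$ be reductive, with $\fg=\fh\oplus\fm$ and $U=\fh^{\oplus g}\oplus\fm^{\oplus(g-1)}$.
Then $\ell(\fh,U)-\dim\fh\geq\kappa_g$.
\end{lemma}

\begin{proof}
Let $R=\CC[t]/(t^m)$.
Partition the elements of $\fh(R)$ that are nonzero modulo $t$ into finitely many smooth irreducible pieces $S$, on each of which $\ad\xi$ has constant $\CC$-ranks $r_\fh$ on $\fh(R)$ and $r_\fm$ on $\fm(R)$.
The pairs $(\xi,u)\in\fh(R)\times U(R)$ with $\xi\in S$ and $\xi\cdot u=0$ form a set of codimension
$$D=m\dim\fh-\dim S+gr_\fh+(g-1)r_\fm.$$

The image of the differential of the action map $G(R)\times S\to\fg(R)$ at $(1,\xi)$ contains $T_\xi S\oplus[\fm(R),\xi]$.
So $G(R)S$ has dimension at least $\dim S+r_\fm$, and on it $\ad\xi$ has rank $r_\fh+r_\fm$.
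The solutions of $[\xi,x_1]=\cdots=[\xi,x_g]=0$ with $\xi\in G(R)S$ therefore have codimension at most
$$m\dim\fg-\dim S-r_\fm+g(r_\fh+r_\fm)=D+m\dim\fm.$$
By Theorems \ref{LctFacts}(5) and \ref{Threshold}, this is at least $m(\dim\fg+\kappa_g)$.
Thus $D\geq m(\dim\fh+\kappa_g)$ for all $m$ and $S$, and we apply Theorem \ref{LctFacts}(5) once more.
\end{proof}

\section{Proofs of the Main Results}

\begin{proof}[Proof of Theorem \ref{MomentTheorem}]
Let $x$ be an $F$-point with closed orbit.
Its stabilizer is reductive, so Theorem \ref{NormalForm} gives a quadratic model $Q:V\to\fh^*$.
Near $x$, the fiber of $\mu$ is the product of $Q^{-1}(0)$ with a smooth germ.
As $\mu$ is flat, the cone $Q^{-1}(0)$ has codimension $\dim\fh$.
By Theorems \ref{ComplexComparison}(2) and \ref{MinimalExponentFacts}(1),
$$\tau(Q)-\dim\fh=\exc(Q^{-1}(0))\geq\exc(\mu).$$
Theorem \ref{ModelRegularity} and Lemma \ref{ClosedOrbits} give the regularity.
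The last assertion is Theorem \ref{ComplexComparison}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainTheorem}]
(1) By Lemmas \ref{TauThreshold} and \ref{Subgroups}, every model in Lemma \ref{CommutatorModel} has $\tau(Q)-\dim\fh\geq\kappa_g$.
Apply Theorem \ref{ModelRegularity} and Lemma \ref{ClosedOrbits}.

(3) By part (1) over $\CC$ and Theorem \ref{ComplexComparison}(1), $\Phi$ is flat and every fiber has excess at least $\kappa_g$.
For the model at $1$, Lemma \ref{TauThreshold} and Theorem \ref{Threshold} give $\tau(Q)=\dim\fg+\kappa_g$.
So by Theorem \ref{ComplexComparison}(2), the excess at the trivial representation is exactly $\kappa_g$.
The remaining statement is Theorem \ref{MinimalExponentFacts}(2).

(2) Near $1$ we have $\Phi=\exp\circ Q$.
Comparing quadratic terms, we may assume after a linear change of coordinates that $Q(x,y)=\sum[x_j,y_j]$.
Choose a nonzero test function $\phi$ on $\fg(F)^g$ with small support, with $\phi\geq0$ and $\hat\phi\geq0$.
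Let $u$ be the density of $Q_*(\phi(x)\phi(y)\,dx\,dy)$.
By \eqref{VolumeFormula},
$$\hat u(\xi)=\int\phi(x)\,\hat\phi([\xi,x_1],\ldots,[\xi,x_g])\,dx\geq c\,\Delta(\ad\xi)^{-g}.$$

Since $G$ is split, the smooth variety $S$ from the proof of Theorem \ref{Threshold} has an $F$-point $\xi_0$.
Let $\chi\geq0$ be a test function on $\fg(F)\setminus0$ with $\chi(\xi_0)>0$.
The points near $\xi_0$ within distance $|\lambda|^{-1}$ of $S(F)$ form a set of volume $\asymp|\lambda|^{-(\dim\fg-d-\epsilon)}$.
On this set $\lambda\ad\xi$ is a bounded perturbation of a matrix of rank $d$, so $\Delta(\lambda\ad\xi)\leq C|\lambda|^d$.
Hence
$$\int\chi(\xi)\hat u(\lambda\xi)\,d\xi\geq c\,|\lambda|^{-\dim\fg-\kappa_g}.$$
By Lemma \ref{ShellBound}, $u$ is not of class $\Lambda^\kappa$ for any $\kappa>\kappa_g$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{ZetaTail}]
Let $u$ be the density, with respect to normalized Haar measure on $K$, of the pushforward of normalized Haar measure on $K^{2g}$.
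By the Frobenius formula for $K/K_m$, the mean of $u$ over $K_m$ is $\sum_{\pi\in\operatorname{Irr}(K/K_m)}(\dim\pi)^{2-2g}$.
Since $u$ is of class $\Lambda^\kappa$, this mean is $u(1)+O(q^{-m\kappa})$.
Letting $m\to\infty$ shows that $u(1)$ is the sum over all of $\operatorname{Irr}K$, and the estimate follows.
\end{proof}

\appendix

\section{Recollections}

We list here the results from the literature that are used above.

\subsection{Thresholds and Minimal Exponents}

For an ideal $I=(f_1,\ldots,f_k)$ on a smooth complex variety, $\lct_xI$ is the supremum of those $t$ for which $|f|^{-t}$ is integrable near $x$.
The zero ideal has threshold $0$.

\begin{theorem}[see \cite{DK,Mustata}]
\label{LctFacts}
The threshold has the following properties.
\begin{enumerate}
\item It takes finitely many values and is lower semicontinuous in the Zariski topology, both in the point and in algebraic families of ideals.
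\item It is unchanged by smooth pullback, and additive for sums of ideals in disjoint sets of variables.
\item It is at most the codimension of the zero set.
\item For a small ball around $x$, it is the supremum of those $t$ with $\vol\{|f|\leq\delta\}=O(\delta^t)$.
\item Its minimum over all points is $\inf_mD_m/m$, where $D_m$ is the codimension of the zero set of $I$ in the space of $\CC[t]/(t^m)$-points of the variety.
\end{enumerate}
\end{theorem}

\begin{theorem}
\label{MinimalExponentFacts}
Let $Z$ and $W$ be as in Definition \ref{Excess}.
\begin{enumerate}
\item $\exc(Z)$ is the minimum of local invariants $\exc_x(Z)$, which are lower semicontinuous in $x$, independent of the embedding, and unchanged by smooth pullback \cite{CDMO}.
By Artin approximation \cite{Artin}, they depend only on the completed local ring.
\item $Z$ is $k$-Du Bois if and only if $\exc(Z)\geq k$, and $k$-rational if and only if $\exc(Z)>k$ \cite{CDMO,CDM}.
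\item The largest pole of the distribution $|W|^s/\Gamma(s+1)$ is $-\tilde\alpha(W)$ \cite[Theorem 1.1]{DLY}.
\end{enumerate}
\end{theorem}

\subsection{Group-Valued Moment Maps}

For a group with a nondegenerate invariant form on its Lie algebra, let $\vartheta,\bar\vartheta$ be the left and right Maurer--Cartan forms, and put $\Omega=\frac1{12}\langle\vartheta,[\vartheta,\vartheta]\rangle$.
Write $\iota_\xi$ for contraction with the vector field generated by $\xi$.

\begin{theorem}[\cite{AMM}; see \cite{Boalch} for complex groups]
\label{QuasiHamiltonian}
There is an invariant algebraic $2$-form $\omega$ on $G^{2g}$ with
$$d\omega=-\Phi^*\Omega,\qquad\iota_\xi\omega=\tfrac12\Phi^*\langle\vartheta+\bar\vartheta,\xi\rangle,\qquad\ker\omega\cap\ker d\Phi=0.$$
For a reductive group $L$, there is an invariant analytic $2$-form $\varpi$ near $0\in\fl$ with
$$d\varpi=-\exp^*\Omega,\qquad\iota_\xi\varpi=\tfrac12\exp^*\langle\vartheta+\bar\vartheta,\xi\rangle-d\langle\cdot,\xi\rangle.$$
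\end{theorem}

The form $\omega$ is a universal expression in Maurer--Cartan forms.
The form $\varpi$ is given at $y\in\fl$ by the power series $(\ad y-\sinh\ad y)/(\ad y)^2$.
Both have rational coefficients, so they are defined over $F$ and satisfy the same identities there.

\begin{thebibliography}{99}

\bibitem{AA} A. Aizenbud and N. Avni, \emph{Representation growth and rational singularities of the moduli space of local systems}, Invent. Math. 204 (2016).
\bibitem{AMM} A. Alekseev, A. Malkin and E. Meinrenken, \emph{Lie group valued moment maps}, J. Differential Geom. 48 (1998).
\bibitem{Artin} M. Artin, \emph{Algebraic approximation of structures over complete local rings}, Publ. Math. IH\'ES 36 (1969).
\bibitem{AKOV} N. Avni, B. Klopsch, U. Onn and C. Voll, \emph{Representation zeta functions of compact $p$-adic analytic groups and arithmetic groups}, Duke Math. J. 162 (2013).
\bibitem{Boalch} P. Boalch, \emph{Quasi-Hamiltonian geometry of meromorphic connections}, Duke Math. J. 139 (2007).
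\bibitem{Budur} N. Budur, \emph{Rational singularities, quiver moment maps, and representations of surface groups}, Int. Math. Res. Not. (2021).
\bibitem{CDM} Q. Chen, B. Dirks and M. Musta\c{t}\u{a}, \emph{The minimal exponent and $k$-rationality for local complete intersections}, J. \'Ec. polytech. Math. 11 (2024).
\bibitem{CDMO} Q. Chen, B. Dirks, M. Musta\c{t}\u{a} and S. Olano, \emph{$V$-filtrations and minimal exponents for local complete intersections}, J. Reine Angew. Math. 811 (2024).
\bibitem{CMN} R. Cluckers, M. Musta\c{t}\u{a} and K. H. Nguyen, \emph{Igusa's conjecture for exponential sums: optimal estimates for non-rational singularities}, arXiv:1810.11340.
\bibitem{CM} D. Collingwood and W. McGovern, \emph{Nilpotent Orbits in Semisimple Lie Algebras}, Van Nostrand Reinhold, 1993.
\bibitem{DLY} D. Davis, A. C. L\H{o}rincz and R. Yang, \emph{Archimedean zeta functions, singularities, and Hodge theory}, arXiv:2412.07849.
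\bibitem{DK} J.-P. Demailly and J. Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler--Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 34 (2001).
\bibitem{GM} W. Goldman and J. Millson, \emph{The deformation theory of representations of fundamental groups of compact K\"ahler manifolds}, Publ. Math. IH\'ES 67 (1988).
\bibitem{GS} V. Guillemin and S. Sternberg, \emph{A normal form for the moment map}, in Differential Geometric Methods in Mathematical Physics, Reidel, 1984.
\bibitem{HSS} H.-C. Herbig, G. Schwarz and C. Seaton, \emph{When does the zero fiber of the moment map have rational singularities?}, Geom. Topol. 28 (2024).
\bibitem{JZ} A. Jaikin-Zapirain, \emph{Zeta function of representations of compact $p$-adic analytic groups}, J. Amer. Math. Soc. 19 (2006).
\bibitem{Kempf} G. Kempf, \emph{Instability in invariant theory}, Ann. of Math. 108 (1978).
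\bibitem{Marle} C.-M. Marle, \emph{Mod\`ele d'action hamiltonienne d'un groupe de Lie sur une vari\'et\'e symplectique}, Rend. Sem. Mat. Univ. Politec. Torino 43 (1985).
\bibitem{Mustata} M. Musta\c{t}\u{a}, \emph{Singularities of pairs via jet schemes}, J. Amer. Math. Soc. 15 (2002).
\bibitem{NV} K. H. Nguyen and W. Veys, \emph{On the motivic oscillation index and bound of exponential sums modulo $p^m$ via analytic isomorphisms}, arXiv:2008.11637.
\bibitem{Reiser} A. Reiser, \emph{Pushforwards of measures on real varieties under maps with rational singularities}, arXiv:1807.00079.
\bibitem{Richardson} R. W. Richardson, \emph{Conjugacy classes in Lie algebras and algebraic groups}, Ann. of Math. 86 (1967).
\bibitem{Wang} W. Wang, \emph{Dimension of a minimal nilpotent orbit}, Proc. Amer. Math. Soc. 127 (1999).

\end{thebibliography}

\end{document}
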